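\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\U}{\mathsf{U}}
\newcommand{\V}{\mathsf{V}}
\newcommand{\HH}{\mathsf{H}}
\newcommand{\dd}{\mathsf{d}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\qtq}[1]{\quad\text{#1}\quad}

\begin{document}
\title[Collisions with a delta potential]{Classification of elastic collisions for the $1d$ cubic NLS with a delta potential}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the focusing $1d$ cubic nonlinear Schr\"odinger equation with a delta potential of any nonzero strength. We show that an incoming multi-soliton collides elastically with the potential if and only if the solution is even or odd, and that otherwise it emits radiation at almost every velocity. The number, sizes and nonzero speeds of the solitons are arbitrary.
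\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the collision of solitons with a point impurity. The model is the focusing cubic nonlinear Schr\"odinger equation (NLS)
\begin{equation}\label{nls}
i\partial_t u=Hu-|u|^2u,\qquad H=-\tfrac12\partial_x^2+q\delta(x),\qquad q\in\R\setminus\{0\}.
\end{equation}
Data in $H^1(\R)$ lead to global solutions, which conserve mass and stay bounded in $H^1$ \cite{FOO,GHW}. The potential imposes the condition $\partial_xu(t,0+)-\partial_xu(t,0-)=2qu(t,0)$. Away from the origin, \eqref{nls} is the integrable equation
\begin{equation}\label{free}
i\partial_tu+\tfrac12\partial_x^2u+|u|^2u=0.
\end{equation}

Masaki, Murphy and Segata \cite{MMS} proved that for $q>0$ small localized solutions of \eqref{nls} consist of radiation alone, and found its asymptotics. Large solutions also contain solitons, and a basic question is whether these can meet the impurity without turning part of their mass into radiation. Even and odd configurations can, because \eqref{nls} then reduces to the integrable Robin or Dirichlet problem on a half-line. Our goal is to prove that there are no other examples.

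By a \emph{multi-soliton} we mean a reflectionless solution of \eqref{free} with finitely many eigenvalues $k_1,\dots,k_N\in\C_+$, repetitions allowed; see Section~\ref{S:solitons}. Its \emph{velocities} are the numbers $-2\re k_j$. Every sum of solitons with distinct velocities is asymptotic, as $t\to-\infty$, to a multi-soliton \cite{ZS}. Breathers and multiple-pole solutions are also included.

To detect radiation we use the distribution of mass among velocities,
\[
\nu_t(E)=\int_{x/t\in E}|u(t,x)|^2\,dx .
\]
An \emph{outgoing distribution} is a vague limit $\nu$ of $\nu_{t_n}$ along some sequence $t_n\to+\infty$. We write $\nu'$ for the density of its absolutely continuous part. Solitons and trapped states produce point masses, so they do not contribute to $\nu'$. We say that $u$ \emph{radiates to the right} if $\log\nu'\in L^1_{\rm loc}(0,\infty)$ for every outgoing distribution $\nu$. In particular, $\nu'(v)>0$ for almost every $v>0$. Radiation to the left is defined in the same way.

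\begin{theorem}\label{T1}
Let $q\neq0$, and let $S$ be a multi-soliton whose velocities are all nonzero. Let $u\in C(\R;H^1)$ be a solution of \eqref{nls} such that
\begin{equation}\label{incoming}
\lim_{t\to-\infty}\|u(t)-S(t)\|_{L^2(\R)}=0.
\end{equation}
\begin{itemize}
\item[(i)] If $u$ is neither even nor odd in $x$, then $u$ radiates both to the right and to the left.
\item[(ii)] If $u$ is even or odd, then on each half-line it coincides for all $t$ with a multi-soliton whose velocities are nonzero. Every outgoing distribution is then a finite sum of point masses.
\end{itemize}
\end{theorem}

Our second result allows a bound state to be present at the impurity in the past.

\begin{theorem}\label{T2}
Let $q\neq0$, and let $u\in C(\R;H^1)$ be a solution of \eqref{nls} that is neither even nor odd. Suppose there are multi-solitons $S_\pm$ and $c>0$ such that
\[
\|u(t,\pm\,\cdot)-S_\pm(t)\|_{L^2(0,1)}\lesssim e^{ct}\qtq{for}t\leq0.
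\]
Then $u$ radiates to the right or to the left.
\end{theorem}

\begin{remark}
Theorem~\ref{T1} assumes no rate in \eqref{incoming} and nothing about $t\to+\infty$. In case (i), the solution cannot split into finitely many localized pieces, even along a sequence of times, whether these are transmitted, reflected or captured. Case (i) applies whenever the eigenvalues of $S$ are not symmetric about the imaginary axis, for example whenever $N$ is odd.

The standing waves of \eqref{nls} are translated solitons on each half-line. Thus Theorem~\ref{T2} covers solitons striking a pinned soliton, and unstable manifolds of standing waves (see \cite{LFFKS}), when the convergence in the past is exponential.
\end{remark}

\begin{remark}
We do not prove soliton resolution for \eqref{nls}. That would require a classification of the states that can remain trapped at the origin. Proposition~\ref{P:rigid} classifies those that are multi-solitons on each half-line, but we cannot show that all trapped states have this form. We also do not construct solutions obeying \eqref{incoming}. The standard tool for this is the compactness method of \cite{MM4}; see \cite{GIS} for a version with a delta potential and a supercritical power.
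\end{remark}

We next describe earlier work. Solitons of \eqref{nls} were studied numerically and through reduced models in \cite{GHW}. Holmer, Marzuola and Zworski \cite{HMZ} and Datchev and Holmer \cite{DH} described the splitting of a fast soliton, on time intervals of logarithmic length in the speed. Holmer and Zworski \cite{HZ} treated weak impurities, and Caliaro and Noja \cite{CN} proved that slow solitons are reflected by a repulsive one. The symmetric case was solved by inverse scattering in \cite{BT,BH,DP}. Explicit elastic solutions on the half-line can be found in \cite{BH,Z}, so part (ii) of Theorem~\ref{T1} is the expected part.

Inelasticity for a non-integrable equation was established by Martel and Merle \cite{MM1,MM2} for the quartic generalized KdV equation, for two solitons of very different or nearly equal sizes. Later results for that equation cover an explicit range of speeds \cite{MM3} and two-soliton collisions \cite{gKdV}. For Schr\"odinger equations, see Perelman \cite{P} and Mu\~noz \cite{Mu}, both in perturbative regimes. We know of no earlier classification of all elastic collisions, for any number of solitons and all parameters, in a non-integrable model that has such collisions.

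\subsection{Strategy of the proof}
Although \eqref{nls} has no known Lax pair, its restriction to each half-line has one. As in the method of Fokas \cite{F}, we regard the time part of the pair as a spectral problem on the line $x=0$. The proof has three steps.

First, \eqref{incoming} forces $u$ to decay exponentially near the origin as $t\to-\infty$. The eigenvalues of the two half-line problems converge exponentially fast, and by a trace inequality they account for all of the mass.

Second, this decay continues the Jost solution analytically to a neighborhood of the real and imaginary axes. The outgoing radiation is bounded below by the boundary values of an analytic function $W$. Either $W\not\equiv0$, and there is radiation at almost every velocity, or $W\equiv0$, and then the Jost solution is rational and $u$ is an exact multi-soliton on the half-line. The uniform bounds needed here come from a subharmonicity argument in the spirit of Levinson's log-log theorem \cite{K}.

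Third, we show that two multi-solitons can be joined across a delta potential only in an even or odd way. Let $g$ be the value of $u$ at the origin, and let $p$ be the mean of the two one-sided derivatives there. Both are meromorphic in $t$, and in general they have poles. The junction condition forces the poles to cancel in the product $\bar gp$, and a growth argument then gives $\bar gp\equiv0$. Complex poles have been used before as an obstruction to the persistence of sine-Gordon breathers under small perturbations \cite{BMW,D}. Our argument has no small parameter.

Section~\ref{S:lax} collects facts about the Lax pair on a half-line. Section~\ref{S:solitons} treats multi-solitons and contains the third step. The second step occupies Section~\ref{S:rad}. In Section~\ref{S:proof} we carry out the first step and prove the theorems.

\subsection*{Notation}
The spectral parameter is $k=\xi+i\eta$. The open quadrants are I--IV, and $\theta=kx+k^2t$. We set $f^*(k)=\overline{f(\bar k)}$, $\sigma_3=\operatorname{diag}(1,-1)$ and $e_2={}^t(0,1)$. For $y={}^t(y_1,y_2)$ we put
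\[
\tilde y={}^t(y_2^*,-y_1^*),\qquad y^\perp={}^t(\bar y_2,-\bar y_1).
\]
Implicit constants may depend on the solutions under consideration.

\section{The Lax pair on a half-line}\label{S:lax}

A \emph{half-line solution} is a bounded continuous map $u:\R\to H^1(0,\infty)$ that solves \eqref{free} for $x>0$. If $u$ solves \eqref{nls}, then $u_\pm(t,x):=u(t,\pm x)$ are half-line solutions. The Zakharov--Shabat system \cite{ZS} is
\begin{equation}\label{lax}
\partial_xy=\U y,\qquad\partial_ty=\V y,
\end{equation}
where
\[
\U=-ik\sigma_3+Q,\quad \V=k\U+\tfrac i2\sigma_3(\partial_xQ+|u|^2),\quad Q=\begin{pmatrix}0&u\\-\bar u&0\end{pmatrix}.
\]

\begin{lemma}\label{L:Phi}
There is a unique continuous matrix solution $\Phi(t,x,k)$ of \eqref{lax} on $\R\times[0,\infty)$ with $\Phi(0,0,k)=I$. It is entire in $k$, and $\det\Phi=1$.

Suppose in addition that $u(t,|x|)$ solves \eqref{free} with right-hand side $h(t)\delta(x)$, where $h$ is continuous. Then $\Phi(t,0,k)$ solves the second equation in \eqref{lax} with $h$ in place of $\partial_xu$.
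\end{lemma}

\begin{proof}
Let $u^\eps$ be a mollification of $u(t,|x|)$ by an even product kernel. The matrix $\mathsf C=\partial_t\U-\partial_x\V+[\U,\V]$ formed from $u^\eps$ is off-diagonal, with
\[
\mathsf C_{12}=-\overline{\mathsf C_{21}}=-i\bigl(i\partial_tu^\eps+\tfrac12\partial_x^2u^\eps+|u^\eps|^2u^\eps\bigr).
\]
Since $u$ is continuous, $\mathsf C\to0$ locally uniformly in $x>0$. Choose $x_0>0$ such that $\partial_xu^\eps(\cdot,x_0)$ converges in $L^1_{\rm loc}$ along a subsequence. Define $\Phi^\eps$ by solving the $t$-equation on $x=x_0$ and then the $x$-equation. Then $\Phi^\eps$ converges locally uniformly. The error $\mathsf E=\partial_t\Phi^\eps-\V\Phi^\eps$ satisfies
\[
\partial_x\mathsf E=\U\mathsf E+\mathsf C\Phi^\eps,\qquad\mathsf E|_{x=x_0}=0,
\]
so the limit solves \eqref{lax}. We normalize it at $(0,0)$. For any continuous solution $y$, the vector $\Phi^{-1}y$ has zero gradient, which gives uniqueness.

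In the last situation, $\mathsf C_{12}$ is a mollification of $-ih\delta$ up to $o(1)$. Hence $\mathsf E|_{x=0}$ tends to $\frac i2\left(\begin{smallmatrix}0&h\\\bar h&0\end{smallmatrix}\right)\Phi$, while $\partial_xu^\eps(t,0)=0$.
\end{proof}

If $y$ is a solution of \eqref{lax}, then so is $\tilde y$. The Wronskian of two solutions is constant. The Hermitian parts of $\U$ and $\V$ do not involve $\partial_xu$:
\[
\U+\U^\dagger=2\eta\sigma_3,\qquad\V+\V^\dagger=2\eta(2\xi\sigma_3+iQ).
\]
Thus inner products of solutions are $C^1$, and $\Phi$ is unitary for real $k$. The transfer matrices $T(z,z')=\Phi(z)\Phi(z')^{-1}$ obey
\begin{equation}\label{trivial}
\|T((t,x),(t,x'))\|\leq e^{|\eta||x-x'|},\qquad\|T((t,x),(s,x))\|\leq e^{(|\im k^2|+C|\eta|)|t-s|}.
\end{equation}

Let $y,z$ be solutions with Wronskian $\pm1$, restricted to a line $x=vt$. Put $\HH=v(\U+\U^\dagger)+\V+\V^\dagger$. Differentiating $\gamma=\langle z,y\rangle/|y|^2$ along the line, we find
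\begin{equation}\label{gamma}
z=\gamma y\pm\frac{y^\perp}{|y|^2},\qquad|\gamma'|\leq\frac{\|\HH\|}{|y|^2},\qquad\|\HH\|\lesssim_v|\eta|(1+|\xi|).
\end{equation}

\begin{lemma}\label{L:compare}
Let $u,u'$ be half-line solutions, with transfer matrices $T,T'$. Let $x$ lie in a closed interval $J$ of length one, and let $|t-s|\leq1$. Then
\[
\|(T-T')((t,x),(s,x))\|\leq e^{C(1+|k|+|\im k^2|)}\sup_{r\text{ between }s,t}\|u(r)-u'(r)\|_{L^2(J)}.
\]
\end{lemma}

\begin{proof}
Normalize $\Phi,\Phi'$ at $(s,x)$, and let $G=\Phi'^{-1}\Phi$. Then
\[
\partial_xG=\Phi'^{-1}(Q-Q')\Phi,\qquad\partial_tG=\Phi'^{-1}(\V-\V')\Phi.
\]
The first identity controls the oscillation of $G$ over $J$. Take $\chi\in C_c^\infty$ supported inside $J$ with $\int\chi=1$. The second identity controls $\partial_t\int\chi G\,dx$, after we integrate the term $\partial_x(Q-Q')$ by parts. All remaining factors are bounded using \eqref{trivial}.
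\end{proof}

\subsection{The Jost solution}

\begin{lemma}\label{L:jost}
For $k\in\C_+$ there is a unique solution $\Psi=\psi e^{i\theta}$ of \eqref{lax} with $\psi={}^t(b,a)\to e_2$ as $x\to\infty$. It is holomorphic in $k$. The following hold uniformly in $(t,x)$.
\begin{itemize}
\item[(i)] We have $0<|\psi|\leq1$, and $|a(t,x,i\eta_0)|\geq\frac12$ for a fixed $\eta_0$. Locally uniformly in $k$, $\psi(t,x,k)$ is a Lipschitz function of $u(t)$ on bounded subsets of $L^2(x,\infty)$.
\item[(ii)] We have
\[
|b|\leq\int_x^\infty e^{-2\eta(y-x)}|u(t,y)|\,dy,\qquad1-|\psi|^2\lesssim(\eta+\eta^{-1})|k|^{-2}.
\]
\item[(iii)] If $\kappa_j$ are the zeros of $a(t,x,\cdot)$ in $\C_+$, then
\begin{equation}\label{trace}
4\sum\im\kappa_j+\frac1\pi\int_\R\log|a|^{-2}\,d\xi\leq\int_x^\infty|u|^2\,dy.
\end{equation}
This holds for any $L^2$ potential in place of $u(t)$.
\item[(iv)] For bounded $D\subset\C_+$ we have $\|\eta\log|\psi|\|_{L^3(D)}\lesssim_D1$.
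\end{itemize}
\end{lemma}

\begin{proof}
The $x$-equation reads
\[
b=-\int_x^\infty e^{2ik(y-x)}ua\,dy,\qquad a=1+\int_x^\infty\bar ub\,dy.
\]
Eliminating $b$ gives a Volterra equation for $a$. Its kernel is dominated by a function of $L^1$ norm at most $\|u\|_{L^2}^2/2\eta$. This gives existence and Lipschitz dependence, together with
\begin{equation}\label{a-large}
a(i\eta)=1-\frac1{2\eta}\int_x^\infty|u|^2\,dy+o(\eta^{-1})\qtq{as}\eta\to\infty.
\end{equation}
Since $\partial_x|\psi|^2=4\eta|b|^2$, we get (i) and the bound for $b$. By Lemma~\ref{L:compare} with $u'=0$, the $t$-equation preserves the normalization at $x=\infty$. Thus $\Psi$ solves both equations.

One integration by parts gives $\|b\|_{L^2_x}\lesssim(1+\eta^{-1})/|k|$. Hence (ii) follows from $1-|\psi|^2=4\eta\|b\|_{L^2_x}^2$. For (iii), compare \eqref{a-large} with the canonical factorization of $a$ and use Fatou's lemma.

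For (iv), write the nonnegative superharmonic function $-\log|a|$ as a superposition of Green functions, Poisson kernels and the function $\eta$, each normalized at $i\eta_0$. The total weight is at most $\log2$. On $D$, the product of $\eta$ with a normalized kernel is $O(1+\log^+|k-\zeta|^{-1})$, where $\zeta$ is the pole. Now apply Minkowski's inequality and $|a|\leq|\psi|\leq1$.
\end{proof}

By (i), the functions $\psi(t,x,\cdot)$ form a normal family, and no limit of $a$ vanishes identically. By (ii), for each $c>0$ there is $K$ such that
\begin{equation}\label{far}
|\psi|\geq\tfrac12\qtq{whenever}k\in\C_+,\quad|\im k^2|\geq c,\quad|k|\geq K.
\end{equation}

Nonnegative subharmonic functions $\phi$ on a disc $D$ satisfy $\sup_{D/2}\phi\lesssim_{p,D}\|\phi\|_{L^p(D)}$ for every $p>0$ \cite[Theorem~4.1]{HL}. Here $D/2$ is the concentric disc of half the radius. Taking $p=\frac18$ and using H\"older's inequality, we obtain
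\begin{equation}\label{submean}
\sup_{D/2}\phi\lesssim_D\int_D|\eta|^5\phi\,d\xi\,d\eta.
\end{equation}

\begin{proposition}\label{P:growth}
Let $v>0$ and $t\geq0$, or let $v=0$ and $t\in\R$. Then
\[
\|\Phi(t,vt,k)\|\lesssim e^{|\im\theta(t,vt)|},
\]
uniformly in $t$ and locally uniformly in $\{k\in\C:\xi\neq-v/2\}$. For $v=0$ and $|\im k^2|\geq c$, the constant is $O_c(|k|)$.
\end{proposition}

\begin{proof}
The norm is unchanged under $k\mapsto\bar k$, so let $\eta>0$. Parametrize the ray by $r=|t|$. Put $\mu=\eta|v+2\xi|$ and $L(r)=-\log|\psi|\geq0$. Then $|\Psi|=e^{\pm\mu r-L(r)}$.

Apply \eqref{gamma} with $y=\Psi$ and $\gamma(0)=0$. In the integral for $\gamma(r)$, the weight $e^{\mp2\mu s}$ concentrates at one end of $[0,r]$. For either sign we obtain
\begin{equation}\label{g1}
\|\Phi\|e^{-\mu r}\lesssim\Bigl(1+\frac{\|\HH\|}\mu\Bigr)\sup_{0\leq s\leq r}e^{2L(s)-\mu\min(s,r-s)}.
\end{equation}
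For $v=0$ we have $\|\HH\|/\mu\lesssim1+|\xi|^{-1}$. Thus \eqref{far} gives the last assertion for large $k$.

Now let $D$ be a closed disc that avoids the line $\xi=-v/2$, and consider
\[
\phi(k)=\bigl(\log\|\Phi(t,vt,k)\|-|\im\theta|\bigr)_+.
\]
This function is continuous and is subharmonic off the real axis. It vanishes on the real axis by unitarity. Hence it is subharmonic in $D$.

On $D\cap\C_+$ we have $\mu\sim\eta$ and $\|\HH\|\lesssim\eta$, and $L$ is uniformly Lipschitz in $s$. For $0\leq j\leq r$ let $L_j=L(j)+L(r-j)$. Using $(L-m)_+\leq L^3/m^2$, we deduce from \eqref{g1} that
\[
\phi\lesssim1+\eta^{-2}\sum_j(1+j)^{-2}L_j^3.
\]
By Lemma~\ref{L:jost}(iv), $\int_D|\eta|^5\phi\lesssim1$ uniformly in $t$. We conclude by \eqref{submean}.
\end{proof}

\section{Multi-solitons and the junction condition}\label{S:solitons}

A solution $u$ of \eqref{free}, on the line or the half-line, is a \emph{multi-soliton} if \eqref{lax} has a solution $Pe^{i\theta}$ in which $P={}^t(b,a)$ has coprime polynomial entries
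\[
a=k^N+a_1k^{N-1}+\dots+a_N,\qquad b=b_1k^{N-1}+\dots+b_N.
\]
In this section, $a$ and $b$ denote these polynomials. We allow $N=0$, which means $u=0$. This description of reflectionless solutions is classical \cite{Da}, and the determinant $\tau$ below is the double Wronskian of \cite{N}.

The $x$-equation gives
\begin{equation}\label{coef}
u=2ib_1,\qquad\partial_xa_1=\tfrac i2|u|^2.
\end{equation}
The Wronskian $\Delta=\det(\tilde P,P)=aa^*+bb^*$ is independent of $(t,x)$. It is positive on $\R$, where it equals $|P|^2$. In particular, the coefficients of $P$ are bounded. The zeros $k_1,\dots,k_N$ of $\Delta$ in $\C_+$ are the \emph{eigenvalues}.

By \eqref{coef}, the $x$-equation is a closed polynomial system for the coefficients, and its solutions are bounded. Together with the analyticity proved next, this shows that a multi-soliton on the half-line extends to one on the line.

\begin{lemma}\label{L:ms}
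Let $u$ be a multi-soliton, and put $g=u(t,0)$ and $h=\partial_xu(t,0)$.
\begin{itemize}
\item[(i)] There is an exponential polynomial $\tau(t,x)$ without real zeros such that the coefficients of $\tau P$ and $\tau\tilde P$ are exponential polynomials. Moreover, $u$ is determined by $(g,h)$.
\item[(ii)] Suppose $(t,x)$ tends to infinity along a straight line on which no $\im\theta(k_j)$ stays bounded. Then $P\to e_2\prod(k-\kappa)$ exponentially fast. The product is over the zeros $\kappa$ of $\Delta$ with $\im\theta(\kappa)\to-\infty$.
\item[(iii)] At $x=0$, with $n=g\bar g$ and a prime denoting $\partial_t$,
\begin{gather}
4a_1'=g\bar h-\bar gh,\label{flux1}\\
\tau'/\tau=2i\bigl(a_1^2-2a_2-\tfrac n4\bigr),\qquad2(\tau'/\tau)'=h\bar h+n^2+i(\bar gg'-g\bar g').\label{flux2}
\end{gather}
\end{itemize}
\end{lemma}

\begin{proof}
We work in the ring of entire functions modulo $\Delta$, which has dimension $2N$. At $(0,0)$, each of $P$ and $\tilde P$ has coprime entries, and $\det(\tilde P,P)\equiv0$. Hence $\tilde P\equiv wP$ there for a unit $w$. Applying $\Phi$, we get for all $(t,x)$
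\begin{equation}\label{system}
\tilde P\equiv EP,\qquad E=we^{2i\theta};\qtq{that is,}a^*\equiv Eb,\quad-b^*\equiv Ea.
\end{equation}

The elements $k^j$ and $Ek^j$, $0\leq j<N$, form a basis. Indeed, suppose $d_1+Ed_2\equiv0$ with $\deg d_i<N$. Then $d_1a-d_2b^*$ and $d_1b+d_2a^*$ are divisible by $\Delta$ and have degree less than $2N$. Both therefore vanish, and so $d_1=d_2=0$.

Let $\tau$ be the determinant of this basis. Cramer's rule applied to \eqref{system} gives the first part of (i). Suppose two multi-solitons have the same $(g,h)$. Then at $x=0$ the function $\det(P_1,P_2)e^{2ik^2t}$ is constant in $t$. Since the coefficients are bounded, it is zero. Thus $P_1=P_2$ at $x=0$, the two systems \eqref{system} agree, and the solutions coincide.

For (ii), let $\Delta_-=\prod(k-\kappa)$, which has degree $N$. Modulo $\Delta_-$, the vector $P\equiv E^{-1}\tilde P$ is exponentially small. It remains to note that $P-\Delta_-e_2$ has degree less than $N$.

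For (iii), let $m=b/a=\sum_{j\geq1}m_jk^{-j}$. The $t$-equation gives
\begin{align}
m'&=(-2ik^2+in)m+kg+\tfrac i2h+(k\bar g-\tfrac i2\bar h)m^2,\label{riccati}\\
a'/a&=-\tfrac i2n-(k\bar g-\tfrac i2\bar h)m.\notag
\end{align}
From the first equation, $m_1=-\frac i2g$, $m_2=\frac14h$ and $m_3=\frac14g'-\frac i8ng$. The coefficients of $k^{-1}$ and $k^{-2}$ in the second equation then give \eqref{flux1} and
\[
(a_2-\tfrac12a_1^2)'=\tfrac i8(h\bar h+n^2)-\tfrac14\bar gg'.
\]
Since $E'=2ik^2E$, the quotient $\tau'/(2i\tau)$ is the sum over $j<N$ of the coefficient of $Ek^j$ in $Ek^{j+2}$. By \eqref{system}, the term $j=N-2$ contributes $-a_2$, the term $j=N-1$ contributes $a_1^2-a_2-|b_1|^2$, and the others vanish. This is the first identity in \eqref{flux2}. The second follows by differentiation.
\end{proof}

Letting $x\to\pm\infty$ in (ii) and using \eqref{coef}, we recover the classical formulas
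\begin{equation}\label{mass}
\psi=P\Big/\prod(k-\bar k_j),\qquad\|u\|_{L^2(\R)}^2=4\sum\im k_j.
\end{equation}
The reflected solution $u(t,-x)$ is a multi-soliton with eigenvalues $-\bar k_j$.

We now come to the main rigidity statement. It places no restriction on the velocities.

\begin{proposition}\label{P:rigid}
Let $q\neq0$, and let $u$ solve \eqref{nls}. If $u_+$ and $u_-$ are multi-solitons, then $u$ is even or odd.
\end{proposition}

\begin{proof}
Let $g=u(t,0)$. By the junction condition, the Neumann values of $u_\pm$ have the form $h_\pm=qg\pm p$. By Lemma~\ref{L:ms}(i), $u$ is even if $p\equiv0$ and odd if $g\equiv0$. We therefore assume $g\not\equiv0$ and show that $A:=\bar gp$ vanishes.

All functions of $t$ that appear lie in the field generated by $t$ and finitely many exponentials $e^{\lambda t}$. For complex $t$, we write $\bar f(t)$ for $\overline{f(\bar t)}$. Let $a,b$ belong to $u_+$. From \eqref{flux1} and \eqref{flux2} for both sides,
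\begin{gather}
A-\bar A=-4a_1',\qquad q(A+\bar A)=\bigl(\tfrac{\tau_+'}{\tau_+}-\tfrac{\tau_-'}{\tau_-}\bigr)',\qquad A\bar A=np\bar p,\label{id1}\\
p\bar p+n^2=\bigl(\tfrac{\tau_+'}{\tau_+}+\tfrac{\tau_-'}{\tau_-}\bigr)'-q^2n-in\bigl(\tfrac{g'}g-\tfrac{\bar g'}{\bar g}\bigr).\label{id2}
\end{gather}

We measure growth in two ways.
\begin{itemize}
\item At a point $t_0\in\C$, let $\dd(f)$ be the order of the pole of $f$, taken negative at a zero. Put $\eps=1$.
\item On a ray $t=re^{i\varphi}$, let $\dd(f)=\lim_{r\to\infty}r^{-1}\log|f|$. Put $\eps=0$. We use only those $\varphi$ for which $\lambda\mapsto\re(\lambda e^{i\varphi})$ is injective on the group generated by the exponents. This excludes countably many $\varphi$, and it ensures that every exponential polynomial has a single dominant term.
\end{itemize}
In both cases we set $\dd(0)=-\infty$, and we have
\[
\dd(f_1f_2)=\dd(f_1)+\dd(f_2),\quad\dd(f_1+f_2)\leq\max\dd(f_i),\quad\dd(f')\leq\dd(f)+\eps.
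\]
Since $q\neq0$, \eqref{id1} and \eqref{id2} give
\begin{equation}\label{val1}
\dd(A+\bar A)\leq2\eps,\qquad\dd(p\bar p+n^2)\leq\max\{2\eps,\dd(n)+\eps\}.
\end{equation}

\emph{Step 1.} Define
\[
\rho=\max\bigl\{\tfrac\eps2,\ \tfrac12\dd(n),\ \tfrac13\dd(A),\ \tfrac13\dd(\bar A),\ \tfrac14\dd(p\bar p)\bigr\}.
\]
We claim that
\begin{equation}\label{val2}
\dd(a_1)\leq\rho,\qtq{and hence}\dd(A-\bar A)\leq\rho+\eps.
\end{equation}
Let $\alpha=\max\{\dd(g)-\rho,\dd(h_+)-2\rho\}$. The definition of $\rho$ gives
\[
\dd(g)\leq\rho+\alpha,\quad\dd(h_+)\leq2\rho+\alpha,\quad\dd(\bar g)\leq\rho-\alpha,\quad\dd(\bar h_+)\leq2\rho-\alpha.
\]
By \eqref{riccati}, for $j\geq1$,
\[
2im_{j+2}=-m_j'+inm_j+\bar g\,(m^2)_{j+1}-\tfrac i2\bar h_+(m^2)_j.
\]
Induction gives $\dd(m_j)\leq j\rho+\alpha$. In the same way, $\dd(\bar m_j)\leq j\rho-\alpha$.

Now $aa^*=\Delta/(1+mm^*)$ as Laurent series in $k$. So the coefficient of $k^{2N-j}$ in the monic polynomial $aa^*$ has $\dd\leq j\rho$. The roots of a monic polynomial $\sum c_jk^{2N-j}$ are bounded by $2\max_{j\geq1}|c_j|^{1/j}$. Since $-a_1$ is a sum of $N$ of these roots, \eqref{val2} follows.

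\emph{Step 2.} We show that $d:=\dd(n)\leq\eps$. Suppose not. Then $\frac32d>2\eps$, because $d$ is an integer when $\eps=1$. By \eqref{val1}, $\dd(p\bar p)=2d$. Hence $\dd(A)+\dd(\bar A)=3d$. As $\dd(A+\bar A)<\frac32d$, we must have
\[
\dd(A)=\dd(\bar A)=\dd(A-\bar A)=\tfrac32d.
\]
Thus $\rho=\frac d2$, and \eqref{val2} yields $d\leq\eps$, a contradiction.

It now follows from \eqref{val1} that $\dd(p\bar p)\leq2\eps$, and so $\dd(A)+\dd(\bar A)\leq3\eps$. If one of $\dd(A),\dd(\bar A)$ exceeded $2\eps$, they would be equal by \eqref{val1}, and their sum would be too large. Therefore
\begin{equation}\label{val3}
\dd(A)\leq2\eps,\qquad\dd(\bar A)\leq2\eps.
\end{equation}

\emph{Step 3.} At a point $t_0$ we now have $\rho\leq\frac23$. By \eqref{val2}, $a_1$ is regular there, and so is $A-\bar A$. If $A$ had a pole, then $\dd(A)=\dd(\bar A)\leq\frac32$, and the pole would be simple. Then $A+\bar A$ would have a nonzero residue. This is impossible, since by \eqref{id1} it is the derivative of a meromorphic function.

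Thus $A$ is entire. It has order at most one, being a quotient of exponential polynomials. By \eqref{val3}, it grows subexponentially along a dense set of rays. By the Phragm\'en--Lindel\"of principle, it has exponential type zero. It is also bounded on $\R$, so it is constant.

Finally, by \eqref{id1} and \eqref{flux2}, the constants $A\pm\bar A$ are derivatives of functions bounded on $\R$. Hence $A=0$.
\end{proof}

\section{Analytic continuation and radiation}\label{S:rad}

The result of this section involves no boundary condition, so it applies outside any localized defect. The letters $a,b$ again denote the entries of $\psi$.

\begin{proposition}\label{P:dichotomy}
Let $u$ be a half-line solution and $S$ a multi-soliton, possibly zero. Suppose that for some $c>0$,
\begin{equation}\label{exp}
\|u(t)-S(t)\|_{L^2(0,1)}\lesssim e^{5ct}\qtq{for}t\leq0.
\end{equation}
Then either $u$ is a multi-soliton or $u$ radiates to the right.
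\end{proposition}

We assume \eqref{exp} throughout the section. Let $P_S,\Delta_S,N_S$ be the data of $S$, and set
\[
\Omega=\{k\in\C:|\im k^2|<c\}.
\]
This is a connected neighborhood of the two axes.

We use the following Phragm\'en--Lindel\"of principle. Let $f$ be holomorphic in $\Omega$, continuous on $\bar\Omega$, and bounded by $e^{C(1+|k|^2)}$. If $|f|\leq B(1+|k|)^m$ on $\partial\Omega$, then $|f|\lesssim_mB(1+|k|)^m$ in $\Omega$. To see this, apply the maximum principle to $f(k)(k-k_0)^{-m}e^{-\eps k^4}$ with $k_0\notin\bar\Omega$.

\begin{lemma}\label{L:Y}
The limit
\begin{equation}\label{defY}
Y(k)=\lim_{j\to\infty}\Phi(-j,0,k)^{-1}P_S(-j,0,k)e^{-ik^2j}
\end{equation}
exists locally uniformly on $\bar\Omega$, and $|Y|\leq e^{C(1+|k|)}$. The solution $Y(t,x,k)=\Phi(t,x,k)Y(k)$ satisfies
\begin{equation}\label{Ypast}
Y(-j,0,k)e^{ik^2j}-P_S(-j,0,k)\to0,\qquad\det(\tilde Y,Y)=\Delta_S.
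\end{equation}
In $\Omega\cap\C_+$ we have $Y=F\Psi$. The function $F(k)$ is meromorphic in $\C_+$, and $|F|\sim|k|^{N_S}$ for large $k\notin\Omega$.
\end{lemma}

\begin{proof}
Proposition~\ref{P:growth} on $\partial\Omega$ and the principle above give
\[
\|\Phi(t,0,k)^{\pm1}\|\lesssim(1+|k|)e^{c|t|}\qtq{on}\bar\Omega.
\]
The difference of two consecutive terms in \eqref{defY} is
\[
\Phi(-j,0)^{-1}\,(T-T_S)((-j,0),(-j-1,0))\,P_S(-j-1,0)e^{-ik^2(j+1)}.
\]
By Lemma~\ref{L:compare} and \eqref{exp}, it is bounded by $e^{C(1+|k|)}e^{-3cj}$. This gives the limit, the bound and \eqref{Ypast}.

For $k\in\Omega\cap\mathrm{II}$, both $Y(-j,0,k)$ and $\Psi(-j,0,k)$ tend to zero. So their Wronskian vanishes there, and by analyticity it vanishes on $\Omega\cap\C_+$. Thus $Y=F\Psi$.

Along a subsequence, $\psi(-j,0,\cdot)\to\psi_\infty\not\equiv0$ and $P_S(-j,0,\cdot)\to P_\infty$. Then \eqref{Ypast} gives $F\psi_\infty=P_\infty$. This identity extends $F$ to $\C_+$, and \eqref{far} gives its size.
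\end{proof}

Fix $t_n\to+\infty$ such that $\nu_{t_n}\to\nu$. By Proposition~\ref{P:growth}, after passing to a subsequence we have
\begin{equation}\label{ell}
\Phi(t_n,0,k)e^{ik^2t_n}\to\ell(k)\qtq{locally uniformly in}\mathrm{III}.
\end{equation}
The limit is bounded near each point of the negative real axis. Define
\[
W(k)=\ell(k)Y(k)=\lim_{n\to\infty}Y(t_n,0,k)e^{ik^2t_n}\qtq{for}k\in\Omega\cap\mathrm{III}.
\]
If $W\not\equiv0$, its boundary values satisfy $\log|W|\in L^1_{\rm loc}(-\infty,0)$. Proposition~\ref{P:dichotomy} therefore follows from the next two lemmas.

\begin{lemma}\label{L:lower}
For almost every $v>0$,
\[
\nu'(v)\geq\frac{|W(-v/2)|^2}{2\pi\Delta_S(-v/2)}.
\]
\end{lemma}

\begin{proof}
Let $0<v_1<v_2$ be points that are not atoms of $\nu$, and let $J\subset(-\frac{v_2}2,-\frac{v_1}2)$ be a compact interval. Write $z_n^i=(t_n,v_it_n)$. By Lemma~\ref{L:jost}(ii), $b(z_n^i,k)\to0$ for each $k\in\C_+$. For $k$ near $J$, the quantity $\im\theta(z_n^2)$ has the sign of $\eta$, and $\im\theta(z_n^1)$ has the opposite sign.

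\emph{The faster ray.} The functions $f_n=Y(z_n^2,k)e^{-i\theta(z_n^2)}$ are holomorphic near $J$. For $\eta\leq0$ they are uniformly bounded by Proposition~\ref{P:growth}. For $\eta>0$ we have $f_n=F\psi(z_n^2)$, so
\[
|f_n|\leq|F|=|Y(k)|/|\psi(0,0,k)|.
\]
By Lemma~\ref{L:jost}(iv) and \eqref{submean}, applied to $\log^+|f_n|$, the $f_n$ are uniformly bounded near $J$. Their first components tend to zero for $\eta>0$. By Vitali's theorem,
\begin{equation}\label{fast}
Y_1(z_n^2,\xi)\to0\qtq{uniformly on}J.
\end{equation}

\emph{Between the rays.} For real $k$, the matrix $T(z_n^1,z_n^2)$ is unitary. Its diagonal entries have the modulus of the coefficient $a$ for the potential $u(t_n)1_{[v_1t_n,v_2t_n]}$. Since $|T_{12}|^2=1-|a|^2\leq\log|a|^{-2}$, inequality \eqref{trace} gives
\[
\int_\R|T_{12}|^2\,d\xi\leq\pi\nu_{t_n}([v_1,v_2]).
\]
On $\R$ we have $|Y|^2=\Delta_S$. Together with \eqref{fast}, this yields
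\begin{equation}\label{slow}
\limsup_{n\to\infty}\int_J\frac{|Y_1(z_n^1,\xi)|^2}{\Delta_S(\xi)}\,d\xi\leq\pi\nu([v_1,v_2]).
\end{equation}

\emph{The slower ray.} By Proposition~\ref{P:growth}, the functions $G^n=Y(z_n^1,k)e^{i\theta(z_n^1)}$ are uniformly bounded in a lower half-neighborhood of $J$. Along a subsequence they converge there to some $G$, and their boundary values converge weak-$*$. At $z_n^1$ we have
\[
a^*G_2^n+b^*G_1^n=\det(\tilde\Psi,Y)e^{2i\theta}\to0.
\]
Since $b^*\to0$, and no limit of $a^*$ vanishes identically, we get $G_2=0$. By \eqref{slow} and weak lower semicontinuity,
\[
\int_J\frac{|G|^2}{\Delta_S}\,d\xi\leq\pi\nu([v_1,v_2]).
\]

For $\eta<0$, the first bound in \eqref{trivial} gives $|Y(t_n,0,k)e^{ik^2t_n}|\leq|G^n(k)|$. So $|W|\leq|G|$, and the same holds for the boundary values. Letting $J$ increase, we obtain
\[
\frac12\int_{v_1}^{v_2}\frac{|W(-v/2)|^2}{\Delta_S(-v/2)}\,dv\leq\pi\nu([v_1,v_2]).
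\]
The lemma follows by differentiation.
\end{proof}

\begin{lemma}\label{L:rational}
If $W\equiv0$, then $u$ is a multi-soliton. If moreover $S=0$, then $u$ has no eigenvalue in $\Omega$, and so its velocities are nonzero.
\end{lemma}

\begin{proof}
Define $\ell$ in the quadrant IV as in \eqref{ell}, with $t_n$ replaced by a sequence of negative integers tending to $-\infty$. By \eqref{Ypast}, $\ell Y=0$ in $\Omega\cap\mathrm{IV}$. By assumption, the same holds in $\Omega\cap\mathrm{III}$.

In each of the two quadrants, $\det\ell=0$, while $\ell\,\tilde\Psi(0,0)=\lim\tilde\psi(t_n,0)$ is not identically zero. So there is a unique meromorphic vector $z(k)$ with
\[
\ell z=0,\qquad\det(\tilde\Psi(0,0),z)=1.
\]

We estimate $z$ for large $k\notin\Omega$ in these quadrants. By \eqref{far}, $|\tilde\Psi(t,0)|\sim|e^{-ik^2t}|$. This grows exponentially in the direction of the $t_n$. Apply \eqref{gamma} with $y=\tilde\Psi$, and choose $\gamma$ to vanish at infinity in that direction. We obtain a solution with Wronskian one that is bounded by $C|k||e^{ik^2t}|$. Its value at $(0,0)$ is annihilated by $\ell$, so that value is $z$. Thus
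\begin{equation}\label{zbound}
|\Phi(t,0,k)z(k)|\lesssim|k||e^{ik^2t}|\qtq{for all}t\in\R.
\end{equation}

In $\Omega\cap\C_-$ we have $\tilde Y=F^*\tilde\Psi$. So \eqref{Ypast} shows that $Y=(\Delta_S/F^*)z$ in $\Omega\cap(\mathrm{III}\cup\mathrm{IV})$. This formula and $Y=F\psi(0,0,\cdot)$ extend $Y$ to a meromorphic function on $\C$. For large $k\notin\Omega$, it is $O(|k|^{N_S+1})$. It therefore has finitely many poles, and by the Phragm\'en--Lindel\"of principle it is polynomially bounded at infinity. Hence $Y$ is rational.

Write $Y=RP_0$, where $R$ is a rational function and $P_0$ has coprime polynomial entries. In $\C_+$ we have $P_0=f\psi(0,0,\cdot)$ for a holomorphic function $f$. Since $\psi\to e_2$ as $k\to i\infty$, we may normalize so that $P_0=k^Ne_2+O(k^{N-1})$.

Consider the entire function $P(t,x,k)=\Phi(t,x,k)P_0(k)e^{-i\theta}$, and let $k\notin\Omega$ be large. In $\C_+$ it equals $f\psi(t,x,k)$, which is $O(|k|^N)$ by \eqref{far}. In $\C_-$ we have $P_0=\det(\tilde\Psi(0,0),P_0)z$. Thus \eqref{zbound} and \eqref{trivial} give
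\[
|P(t,x,k)|\leq|P(t,0,k)|\lesssim|k|^{N+1}.
\]
By the Phragm\'en--Lindel\"of principle, $P$ is a polynomial. Letting $k\to i\infty$ shows that $P=k^Ne_2+O(k^{N-1})$. Its entries are coprime because $\Phi$ is invertible. So $u$ is a multi-soliton.

If $S=0$, then $RR^*\Delta=1$. Since $Y$ is holomorphic in $\Omega$, the function $R$ has no pole there. Hence $\Delta$ has no zero in $\Omega$.
\end{proof}

\section{Proof of the main results}\label{S:proof}

\begin{proof}[Proof of Theorem~\ref{T2}]
By Proposition~\ref{P:rigid}, at least one of $u_+$ and $u_-$ is not a multi-soliton. Apply Proposition~\ref{P:dichotomy} to it.
\end{proof}

For Theorem~\ref{T1}, we must first produce a rate of decay.

\begin{proposition}\label{P:rate}
Under the hypotheses of Theorem~\ref{T1}, there is $c>0$ such that
\[
\|u(t)\|_{L^2(-1,1)}\lesssim e^{ct}\qtq{for}t\leq0.
\]
\end{proposition}

\begin{proof}
Let $k_j$ be the eigenvalues of $S$, and consider the Jost solution of $u_+$ at $x=1$. By Lemma~\ref{L:ms}(ii), \eqref{mass} and Lemma~\ref{L:jost}(i), as $t\to-\infty$ we have $\|u(t)\|_{L^2(1,2)}\to0$ and
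\begin{equation}\label{blaschke}
\psi(t,1,k)\to e_2\prod_{\re k_j>0}\frac{k-k_j}{k-\bar k_j}\qtq{locally uniformly in}\C_+.
\end{equation}
Let $B\subset\mathrm I$ be a closed disc centered at an eigenvalue $k_*$ of multiplicity $m_*$, containing no other eigenvalue. Let $s(t)$ be the sum of the zeros of $a(t,1,\cdot)$ in $B$. By Hurwitz's theorem, $s(t)\to m_*k_*$. We show that the convergence is exponential.

By Lemma~\ref{L:compare} with $u'=0$,
\[
T((t-1,1),(t,1))\to e^{ik^2\sigma_3}\qtq{uniformly on}B,
\]
and $|e^{ik^2}|<1$ there. So for $t\leq t_*$, with $t_*$ sufficiently negative, these matrices act on slopes $y_1/y_2$ as contractions of the closed unit disc, with a fixed ratio $\lambda<1$. By \eqref{blaschke}, we may also assume that $|b|<|a|$ on $\partial B$ for $t\leq t_*$.

Fix $t_1\in[t_*-1,t_*]$, and let $y$ be the solution with $y(t_1,1,k)=e_2$. At the points $(t_1-j,1)$, the component $y_2$ has no zero in $B$. Thus $r_j=\Psi_2/y_2$ is holomorphic in $B$, with the same zeros as $a(t_1-j,1,\cdot)$. On $\partial B$, the slopes of $\Psi$ and $y$ differ by $O(\lambda^j)$. Hence $r_{j+1}/r_j=1+O(\lambda^j)$ there. For large $j$, the argument principle gives
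\[
s(t_1-j-1)-s(t_1-j)=-\frac1{2\pi i}\oint_{\partial B}\log\frac{r_{j+1}}{r_j}\,dk=O(\lambda^j),
\]
uniformly in $t_1$. This proves the claim.

Summing over the eigenvalues in I and using \eqref{trace}, we get
\[
\int_1^\infty|u(t,x)|^2\,dx\geq4\sum_{\re k_j>0}\im k_j-Ce^{2ct}
\]
for some $c>0$. The same argument for $u_-$ bounds the mass in $x<-1$ from below, with the sum over $\re k_j<0$. By conservation of mass and \eqref{mass}, the total mass of $u$ is $4\sum\im k_j$. The proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T1}]
By Proposition~\ref{P:rate}, the results of Section~\ref{S:rad} apply to $u_+$ and $u_-$, with the comparison multi-soliton in \eqref{exp} equal to zero. Let $g=u(t,0)$.

(i) Suppose that $u$ does not radiate to the right; the other case follows by reflection. By Lemmas~\ref{L:lower} and~\ref{L:rational}, $u_+$ is a multi-soliton with nonzero velocities. By Lemma~\ref{L:ms}(ii), $g$ and $h_+=\partial_xu_+(t,0)$ decay exponentially as $t\to+\infty$.

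We have
\[
u_+(t,|x|)+u_-(t,|x|)=u(t,x)+u(t,-x),
\]
and the same identity holds for the cubic terms. Hence $u_-(t,|x|)$ solves \eqref{free} with right-hand side $(2qg-h_+)\delta$. By Lemma~\ref{L:Phi}, the $t$-equation for $u_-$ at $x=0$ is then an ordinary differential equation. Its coefficients converge exponentially to $-ik^2\sigma_3$ as $t\to+\infty$.

Volterra iteration gives a solution $Z(t,k)$ with $Ze^{-ik^2t}\to e_2$ as $t\to+\infty$. It is holomorphic in $\Omega'=\{|\im k^2|<c'\}\subset\Omega$ for some $c'>0$. Let $Y$ and $W$ be the functions of Section~\ref{S:rad} for $u_-$. In $\Omega'\cap\mathrm I$, both $Z$ and $Y=F\Psi$ tend to zero as $t\to+\infty$. So $\det(Y,Z)=0$ there, and hence on all of $\Omega'$.

Since $Z$ also decays in $\Omega'\cap\mathrm{III}$, we get $W\equiv0$. By Lemma~\ref{L:rational}, $u_-$ is a multi-soliton. By Proposition~\ref{P:rigid}, $u$ is even or odd.

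(ii) We work with $u_+$. If $u$ is even, Lemma~\ref{L:Phi} applies with $h=qg$. A direct computation then gives
\[
\Phi(t,0,-k)K(k)=K(k)\Phi(t,0,k),\qquad K(k)=\operatorname{diag}\bigl(\tfrac{iq}2-k,\tfrac{iq}2+k\bigr).
\]
If $u$ is odd, it solves \eqref{free} on the whole line. The construction in Lemma~\ref{L:Phi} then works on $\R^2$, and \eqref{lax} is invariant under $(x,k)\mapsto(-x,-k)$. So the same identity holds with $K=I$.

In either case, \eqref{defY} gives
\[
K_{22}(k)\,Y(t,0,-k)=K(k)\,Y(t,0,k).
\]
For $k\in\Omega\cap\mathrm I$, the right-hand side tends to zero as $t\to+\infty$. Therefore $W(-k)=0$. By Lemma~\ref{L:rational}, $u_+$ is a multi-soliton with nonzero velocities, and $u_-=\pm u_+$. Finally, \eqref{coef} and Lemma~\ref{L:ms}(ii) show that the mass between two rays tends to zero unless one of the velocities lies between them.
\end{proof}

\end{document}
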